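\documentclass[12pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,booktabs,hyperref}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\OO}{\mathcal{O}}
\DeclareMathOperator{\N}{N}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{mainthm}{Theorem}
\newtheorem{maincor}[mainthm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\title{Catalan's equation over imaginary quadratic fields via Kummer descent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that, in all but finitely many imaginary quadratic fields, the equation
$x^m-y^n=1$ has no solution in nonzero integers with $m,n\geq 3$. In fact, all
imaginary quadratic rings of integers together contain only finitely many pairs
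of consecutive perfect powers outside $\Z$. The main step is an effective bound
for the exponents that does not depend on the field. It holds for all CM
extensions of a fixed totally real field. The proof applies Kummer descent to a
solution and its complex conjugate together, which removes the class group of
the varying field from Tijdeman's method.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $F$ be a number field, and consider Catalan's equation
\begin{equation}\label{eq:catalan}
  x^m-y^n=1,\qquad x,y\in\OO_F\setminus\{0\},\quad m,n\geq 2.
\end{equation}
For $F=\Q$, Tijdeman \cite{Tij} bounded the solutions effectively, and
Mih\u{a}ilescu \cite{Mih} proved Catalan's conjecture that the only ones are
$(\pm3)^2-2^3=1$. Brindza, Gy\H{o}ry and Tijdeman \cite{BGT} extended Tijdeman's
theorem to every $F$, for $mn>4$ and $x,y$ not roots of unity. Brindza
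\cite{Bri} treated $S$-integers, and Koymans \cite{Koy} finitely generated
domains. All these bounds depend on the ring, so they leave room for new
solutions, with ever larger exponents, in each new field. Imaginary quadratic
fields are the first case to examine. Those of class number one are studied in
\cite{CNF}, and Balasubramanian and Pandey \cite{BP} solved
\eqref{eq:catalan} over $\Z[i]$ when an exponent is even. They observe that a
complete list of solutions is out of reach of the known bounds for any
$F\neq\Q$. Our main result is that, for all but finitely many imaginary
quadratic fields, there are no solutions with $m,n\geq3$.

\subsection*{The Diophantine statement}
Fix a totally real number field $K$. By a \emph{CM extension} we mean a totally
imaginary quadratic extension $F$ of $K$. For $K=\Q$ these are the imaginary
quadratic fields. Call an algebraic number \emph{non-torsion} if it is neither
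zero nor a root of unity. Our first theorem makes the bound of \cite{BGT} for
the exponents independent of $F$.

\begin{mainthm}\label{thm:exponents}
There is an effectively computable constant $C(K)$ with the following property.
Let $F$ be any CM extension of $K$, and let $(x,y,m,n)$ be a solution of
\eqref{eq:catalan} with $x$ and $y$ non-torsion. If $m,n\geq3$, or if
$x^m\notin K$, then $\max(m,n)\leq C(K)$.
\end{mainthm}

The last hypothesis excludes solutions such as $x=\sqrt{1-2^n}$, $y=-2$, $m=2$
with $n$ odd, in which the field is simply chosen to contain a square root.
Solutions with $x^m\notin K$ do exist. For instance,
\[
  \Bigl(\frac{1-\sqrt{-7}}{2}\Bigr)^{2}-\Bigl(\frac{1+\sqrt{-7}}{2}\Bigr)^{3}=1,
  \qquad (5-2\sqrt{-23})^2-(1+\sqrt{-23})^3=1.
\]

\begin{mainthm}\label{thm:finite}
Let $F$ run over all CM extensions of $K$, and let $(x,y,m,n)$ run over the
solutions of \eqref{eq:catalan} with $x^m\notin K$ and
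$(m,n)\neq(2,2),(3,3)$. Then $x^m$ takes only finitely many values. For $K=\Q$
this holds without any restriction on $(m,n)$.
\end{mainthm}

\begin{maincor}\label{cor:catalan}
For all but finitely many imaginary quadratic fields $F$, equation
\eqref{eq:catalan} has no solution with $m,n\geq3$.
\end{maincor}

\begin{proof}
Discard $\Q(i)$, $\Q(\sqrt{-3})$, and the fields generated by the finitely many
values in Theorem~\ref{thm:finite}. In any other field a solution has
$x^m\in\Z$, so $\bar x/x$ is a root of unity and $\bar x=\pm x$. If
$\bar x=-x$, then $m$ is even and $x^m=(x^2)^{m/2}$, with $x^2\in\Z$ and
$m/2\geq2$. In both cases $x^m$ is a perfect power in $\Z$, and likewise so is
$y^n$. Mih\u{a}ilescu's theorem gives $x^m=9$. Then $(x\bar x)^m=81$, so $m=4$
and $F=\Q(\sqrt{-3})$, which was discarded.
\end{proof}

\begin{remark}
Theorem~\ref{thm:finite} uses Roth's theorem, and we cannot list the exceptional
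fields in Corollary~\ref{cor:catalan}. In particular we do not solve
\eqref{eq:catalan} over $\Z[i]$. The proofs also do not cover real quadratic
fields, where a large integer can have a small conjugate.
\end{remark}

\subsection*{Summary of the proofs}
Tijdeman's method writes $x-1$ and $y+1$ as powers, up to small factors, and
inserts these expressions into two linear forms in logarithms. In $F$ one only
knows that the corresponding \emph{ideals} are powers, and the passage to
elements brings in the class group of $F$. We avoid it as follows.

\begin{enumerate}
\item \textbf{Kummer descent (Section~\ref{sec:descent}).} We replace $x$ by the
polynomial $G_x(T)=(T-x)(T-\bar x)$. If $f(x)=y^n$, then the value of $G_x$ at a
root of $f$ is an $n$th power, up to controlled factors, in a field that does
not depend on $F$. Since $x$ and $\bar x$ have the same absolute value at every
archimedean place, the approximations we need survive this replacement. This
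bounds either exponent in terms of a divisor of the other.
\item \textbf{Two linear forms (Section~\ref{sec:thm1}).} When both exponents
are odd primes, we take the norms to $K$ of Tijdeman's two expressions. A norm
can equal $1$ although the expression does not. For the first expression this
forces $x$ to have small height. For the second it forces the relevant ideal to
be principal, so that we can work in $F$ after all.
\item \textbf{Fixed exponents (Section~\ref{sec:thm2}).} The descent produces
approximations of exponent $n/2$ in a fixed field, so Roth's theorem applies
when an exponent is at least $5$. The other cases reduce to four elliptic curves.
\end{enumerate}

The plan of step (2) is that of \cite{Tij} and \cite{BGT}, and the bound in step
(1) is a uniform version of a theorem of Schinzel and Tijdeman \cite{ST}.
Evaluating $G_x$ at the roots of $f$ is the usual descent map for cyclic covers
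of the line \cite{PS}, applied to a divisor of degree two. For a fixed curve,
general finiteness theorems on integral points of bounded degree are due to
Corvaja and Zannier \cite{CZ} and to Levin \cite{Lev}. They give no control as
the exponents vary, and we do not use them.

\subsection*{Notation}
Throughout, $F$ is a CM extension of $K$, its nontrivial automorphism over $K$
is $w\mapsto\bar w$, and $\N(w)=w\bar w$. Every embedding $F\to\C$ carries this
automorphism to complex conjugation. We write $h$ for the absolute logarithmic
Weil height and put $\log^+=\max(0,\log)$. The height of an algebraic integer is
the mean of $\log^+$ of the absolute values of its conjugates. We use freely
\[
  h(uv)\leq h(u)+h(v),\qquad h(u^k)=|k|\,h(u),\qquad |h(1-u)-h(u)|\leq\log2.
\]
By the theorems of Northcott and Kronecker, there is an effective $c_0>0$,
depending only on $[K:\Q]$, such that
\begin{equation}\label{eq:c0}
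  h(w)\geq c_0\qquad\text{for all non-torsion } w\in F.
\end{equation}
No constant in this paper depends on $F$.

\section{The approximation theorems}

We use three known results. The first is the lower bound for linear forms in
logarithms of Baker and W\"ustholz \cite{BW}, in multiplicative form. Note that
it depends on the field only through its degree.

\begin{theorem}\label{thm:baker}
Let $\alpha_1,\dots,\alpha_k\in\C^\times$ lie in a number field of degree at
most $D$, and let $b_1,\dots,b_k$ be integers with $|b_i|\leq B$, where
$B\geq2$. If $\xi=\prod\alpha_i^{b_i}\neq1$, then
\[
  \log^+\frac{1}{|\xi-1|}\leq C(k,D)\,\log B\,\prod_{i=1}^k\max(1,h(\alpha_i)),
\]
where $C(k,D)$ is effectively computable.
\end{theorem}

The second is Roth's theorem over number fields \cite[Theorem 6.2.3]{BG}.

\begin{theorem}\label{thm:roth}
Let $L$ be a number field, let $g\in L[T]$ be separable, and let $\epsilon>0$.
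For all $\beta\in L$ with $g(\beta)\neq0$,
\[
  \frac{1}{[L:\Q]}\sum_{\tau\colon L\to\C}\log^+\frac{1}{|\tau(g(\beta))|}
  \leq(2+\epsilon)h(\beta)+O_{L,g,\epsilon}(1).
\]
\end{theorem}

The usual statement has one algebraic target at each place. To obtain the form
above, choose at each archimedean place the root of $g$ nearest to $\beta$; there
are finitely many such choices. The third result is Siegel's theorem
\cite[Theorem IX.3.1]{Sil}.

\begin{theorem}\label{thm:siegel}
Let $E\colon Y^2=X^3+aX+b$ be an elliptic curve over $K$, and let $\epsilon>0$.
For every embedding $\tau\colon K\to\C$ and all $Q\in E(K)\setminus\{O\}$,
\[
  \log^+|\tau X(Q)|\leq\epsilon\,h(X(Q))+O_{E,K,\epsilon}(1).
\]
\end{theorem}

\section{Kummer descent}\label{sec:descent}

\subsection{The norm polynomial}
For $x\in\OO_F$ put
\[
  G_x(T)=(T-x)(T-\bar x)\in\OO_K[T].
\]

\begin{lemma}\label{lem:descent}
Let $L\supseteq K$ be a number field. There are effectively computable elements
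$\eta_1,\dots,\eta_s\in L^\times$, depending only on $L$, with the following
property. Let $f\in\OO_K[T]$ be monic, let $\theta\in L$ be a simple root of $f$,
and let $M$ be a positive integer divisible by $f'(\theta)$. If $x,y\in\OO_F$
satisfy $f(x)=y^n\neq0$, then
\[
  G_x(\theta)=\delta\,\eta_1^{r_1}\cdots\eta_s^{r_s}\,\alpha^n
\]
with $\delta,\alpha\in L^\times$ and $0\leq r_i<n$, where
\[
  h(\delta)\leq6\log M+O(1),\qquad
  h(\alpha)\leq\frac{h(G_x(\theta))+6\log M}{n}+O(1).
\]
The implied constants are effective and depend only on $L$.
\end{lemma}

\begin{proof}
Put $D=[L:\Q]$. By Minkowski's theorem there is an effective $c\geq1$ such that
every nonzero ideal $\mathfrak b\subseteq\OO_L$ contains an element
$\gamma\neq0$ whose conjugates all have absolute value at most
$c\,[\OO_L:\mathfrak b]^{1/D}$. The integral ideal $\gamma\mathfrak b^{-1}$ has
norm at most $c^D$. Let $S$ be the set of primes of $L$ of norm at most $c^D$.
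Then $\gamma$ generates $\mathfrak b\OO_{L,S}$. In particular $\OO_{L,S}$ is a
principal ideal domain. Let $\eta_1,\dots,\eta_s$ generate its unit group.

The algebra $F\otimes_KL$ is either a field or $L\times L$. In its maximal order
we have $y^n=(x-\theta)\Phi$, where $\Phi\equiv f'(\theta)\pmod{x-\theta}$. Let
$v$ be the normalized valuation at a maximal ideal of this order. Either
$0\leq v(x-\theta)\leq v(f'(\theta))$, or else $v(\Phi)=v(f'(\theta))$ and so
$v(x-\theta)\equiv-v(f'(\theta))\pmod n$. Hence
\[
  (x-\theta)=\mathfrak d\,\mathfrak a^n
\]
for fractional ideals $\mathfrak a$ and $\mathfrak d$ such that $M\mathfrak d$
and $M\mathfrak d^{-1}$ are integral. The norm of $x-\theta$ to $L$ is
$G_x(\theta)$. Taking norms, we get
$(M^2G_x(\theta))=\mathfrak b\,\mathfrak c^n$, where $\mathfrak c$ is a
fractional ideal of $L$ and $\mathfrak b$ is an integral ideal dividing $M^4$.

Choose $\gamma\in\mathfrak b$ as above and put $\delta=\gamma/M^2$. Then
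$h(\gamma)\leq4\log M+\log c$, which gives the bound for $h(\delta)$. As
$\mathfrak c\,\OO_{L,S}$ is principal, $G_x(\theta)/\delta$ is an $S$-unit times
an $n$th power. Reducing the exponents of the $\eta_i$ modulo $n$ gives the
factorization. Finally,
$n\,h(\alpha)\leq h(G_x(\theta))+h(\delta)+n\sum h(\eta_i)$.
\end{proof}

\subsection{Superelliptic equations}

\begin{proposition}\label{prop:super}
Let $f\in\OO_K[T]$ be monic and separable, of degree at least $2$. Consider the
solutions of
\[
  f(x)=y^n\neq0,\qquad x,y\in\OO_F,\quad n\geq2,
\]
over all CM extensions $F$. If $\deg f=2$, require also that $f(x)\notin K$.
\begin{enumerate}
\item If $y$ is non-torsion, then $n$ is effectively bounded in terms of $K$ and
$f$.
\item For each $n\geq5$ there are only finitely many $x$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $L$ be the splitting field of $f$ over $K$. Until the last paragraph, the
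implied constants are effective and depend only on $K$ and $f$.

There are roots $\theta,\theta'$ of $f$ with $G_x(\theta)\neq G_x(\theta')$.
Otherwise $f$ would divide the monic quadratic $G_x-G_x(\theta)$ and so be equal
to it. This would give $\deg f=2$ and $f(x)=f(\bar x)\in K$, contrary to our
hypothesis. Put
\[
  \rho=G_x(\theta)/G_x(\theta')\neq1.
\]
For each embedding $\tau\colon L\to\C$, the two roots of $\tau G_x$ are complex
conjugates. Let $R_\tau$ be their common absolute value, so that $h(x)$ is the
mean of the numbers $\log^+R_\tau$. The algebraic integers $G_x(\theta)$ and
$G_x(\theta')$ both have absolute value $O(\max(1,R_\tau)^2)$ under $\tau$. Hence
each of them, and also their ratio $\rho$, has height at most $2h(x)+O(1)$.
Moreover,
\[
  \rho-1=\frac{(\theta-\theta')(\theta+\theta'-x-\bar x)}{G_x(\theta')}.
\]
For large $R_\tau$ the numerator has absolute value $O(R_\tau)$ under $\tau$,
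and the denominator at least $R_\tau^2/4$. So for every $\tau$,
\begin{equation}\label{eq:close}
  \log^+\frac{1}{|\tau\rho-1|}\geq\log^+R_\tau-O(1).
\end{equation}
Applying Lemma~\ref{lem:descent} to $\theta$ and to $\theta'$, we obtain
\begin{equation}\label{eq:rho}
  \rho=\delta\,\eta_1^{r_1}\cdots\eta_s^{r_s}\beta^n,\qquad
  \delta,\beta\in L^\times,\quad |r_i|<n,\quad h(\delta)=O(1).
\end{equation}
The bound for $h(\rho)$ then gives
\begin{equation}\label{eq:beta}
  h(\beta)\leq 2h(x)/n+O(1).
\end{equation}

(1) Choose $\tau$ with $\log^+R_\tau\geq h(x)$, and apply
Theorem~\ref{thm:baker} to the image of \eqref{eq:rho} under $\tau$. By
\eqref{eq:close} and \eqref{eq:beta}, there is an effective $c_1$ with
\[
  h(x)\leq c_1\bigl(h(x)/n+1\bigr)\log n.
\]
Thus either $n\leq2c_1\log n$, or $h(x)\leq2c_1\log n$. In the second case
\eqref{eq:c0} gives $c_0n\leq h(f(x))\ll\log n$. In both cases $n$ is bounded.

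(2) Fix $n\geq5$. The factor $\kappa=\delta\prod\eta_i^{r_i}$ in \eqref{eq:rho}
lies in a finite subset of $L^\times$. Average \eqref{eq:close} over $\tau$, and
apply Theorem~\ref{thm:roth} to $g=\kappa T^n-1$ with $\epsilon=1/4$. This gives
\[
  h(x)\leq\tfrac94h(\beta)+O(1)\leq\tfrac{9}{10}h(x)+O(1),
\]
where the constants now depend on $n$ and are ineffective. So $x$ has bounded
height and degree, and Northcott's theorem finishes the proof.
\end{proof}

\section{Proof of Theorem \ref{thm:exponents}}\label{sec:thm1}

\subsection{The degenerate cases}
The next two lemmas deal with the cases in which the norms used below are equal
to $1$.

\begin{lemma}\label{lem:deg1}
Let $p\geq3$ be odd, and let $x\in\OO_F$ satisfy $\N(1-x)^p=\N(1-x^p)$. Then
$h(x)\leq\log(2p)$.
\end{lemma}

\begin{proof}
Put $t=x+\bar x\in\OO_K$. Under any embedding of $F$ in $\C$ we have
$|1-x|^p=|1-x^p|$. If $|x|\geq1$, it follows that
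\[
  |1-t|=\bigl||1-x|^2-|x|^2\bigr|
  =|x|^2\,\bigl||1-x^{-p}|^{2/p}-1\bigr|\leq|x|^{2-p}\leq|x|^{-1}.
\]
Here we used $|u^{2/p}-1|\leq|u-1|$ for $u\geq0$. If $|x|<1$, then
$|1-t|\leq3$. So $\log|1-t|\leq\log3-\log^+|x|$ under every embedding. If
$t\neq1$, the mean of the left side over all embeddings is nonnegative, and
$h(x)\leq\log3$.

If $t=1$, then $1-x=\bar x$, and the hypothesis reads $\N(x^p)=\N(1-x^p)$. This
says that $x^p+(1-x)^p=1$. Suppose that $|x|\geq2p$ under some embedding, and put
$w=1/x$. Then $1-(1-w)^p=w^p$. But
\[
  |1-(1-w)^p|\geq p|w|-(p|w|)^2\geq p|w|/2>|w|^p.
\]
Hence all conjugates of $x$ have absolute value less than $2p$.
\end{proof}

\begin{lemma}\label{lem:deg2}
Let $p,q$ be coprime positive integers, and let $a,b\in\OO_F$ be nonzero and
coprime, with $\N(a)^p=\N(b)^q$. Then there are $w\in F^\times$ and a root of
unity $\zeta\in F$ such that
\[
  a^p/b^q=\zeta\,(w/\bar w)^{pq},\qquad h(w)=h(b)/p.
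\]
\end{lemma}

\begin{proof}
We have $a^p\bar a^p=b^q\bar b^q$, where $a$ is coprime to $b$ and $\bar a$ is
coprime to $\bar b$. So $a^p$ and $\bar b^q$ divide each other, and
$\zeta_0=a^p/\bar b^q$ is a unit. Since $\N(\zeta_0)=1$, all its conjugates have
absolute value $1$, and it is a root of unity. Choose integers $i,j$ with
$qi+pj=1$, and put $w=a^i\bar b^j$. Then $w^p=\zeta_0^i\,\bar b$. Both
assertions follow, because $a^p/b^q=\zeta_0(\bar b/b)^q$.
\end{proof}

\subsection{Odd prime exponents}

\begin{proposition}\label{prop:primes}
Let $p\leq q$ be odd primes, and let $x,y\in\OO_F$ be non-torsion, with
$x^p+y^q=1$. Then $p$ is effectively bounded in terms of $K$.
\end{proposition}

\begin{proof}
All constants in this proof are effective and depend only on $K$. By
\eqref{eq:c0} we have $h(x),h(y)\gg1$, and the equation gives
\begin{equation}\label{eq:heights}
  |p\,h(x)-q\,h(y)|\leq\log2.
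\end{equation}
Fix an embedding $F\subset\C$ for which $|x|$ is maximal, and put $z=x^p$. Then
$\log|x|\geq h(x)$, so $\log|z|\geq c_0p$ and we may assume that $|z|\geq2$.
Then $|y|^q\geq|z|/2$, and \eqref{eq:heights} gives
\begin{equation}\label{eq:ylarge}
  \log|y|\geq h(y)-1.
\end{equation}

\emph{Step 1: we may assume that $p<q$, and}
\begin{equation}\label{eq:twolog}
  p\ll h(y)\log q.
\end{equation}
We have $(-y)^qx^{-p}-1=-1/z\neq0$. Theorem~\ref{thm:baker}, applied in $F$,
gives
\[
  p\,h(x)\leq\log|z|\ll h(x)h(y)\log q,
\]
which is \eqref{eq:twolog}. If $p=q$, we apply it instead to the single number
$-y/x$, which has height $O(h(x))$. This gives $p\,h(x)\ll h(x)\log p$, so $p$
is bounded. From now on $p<q$.

\emph{Step 2: the descent.} Apply Lemma~\ref{lem:descent} with $L=K$ and
$\theta=1$, first to $x^p-1=(-y)^q$ with $M=p$, and then to $y^q-1=(-x)^p$ with
$M=q$. We obtain factorizations in $K$,
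\begin{equation}\label{eq:factor}
  \N(1-x)=\delta\,\alpha^q\prod_i\eta_i^{r_i},\qquad
  \N(1-y)=\delta'\beta^p\prod_i\eta_i^{r_i'},
\end{equation}
with $0\leq r_i<q$ and $0\leq r_i'<p$, and with $h(\delta),h(\delta')\ll\log q$.
Since $h(\N(1-u))\leq2h(u)+2\log2$ for $u\in F$, the lemma and
\eqref{eq:heights} give
\begin{equation}\label{eq:ab}
  h(\alpha)\leq\frac{2h(y)}{p}+O(1),\qquad
  h(\beta)\leq\frac{2h(y)}{p}+O(\log q).
\end{equation}

\emph{Step 3: $q\ll p(\log q)^3$.} By \eqref{eq:heights} it is enough to show
that
\begin{equation}\label{eq:goal3}
  h(x)\ll h(y)(\log q)^3.
\end{equation}
This is clear if $h(x)\leq\log(2p)$, so suppose that $h(x)>\log(2p)$. Then
$|x|>2p$. Put
\[
  \mu=\frac{(1-x)^p}{y^q}=\frac{(1-1/x)^p}{1-1/z}.
\]
We have $|\mu-1|\ll p/|x|$, and hence $|\N(\mu)-1|\ll p/|x|$. By
Lemma~\ref{lem:deg1}, $\N(\mu)\neq1$. By \eqref{eq:factor},
\[
  \N(\mu)=\delta^p\,\bigl(\alpha^p/\N(y)\bigr)^q\prod_i\eta_i^{pr_i}.
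\]
The exponents are at most $q^2$. By \eqref{eq:ab} and \eqref{eq:twolog},
\[
  h\bigl(\alpha^p/\N(y)\bigr)\leq4h(y)+O(p)\ll h(y)\log q.
\]
Theorem~\ref{thm:baker} now gives $\log|x|\ll h(y)(\log q)^3$, which implies
\eqref{eq:goal3}.

\emph{Step 4: $p\ll(\log q)^5$.} If $|y|<10q$, this follows from
\eqref{eq:ylarge} and \eqref{eq:twolog}. So suppose that $|y|\geq10q$. Then
$|x|^p\geq|y|^q-1\geq|y|^p$, so $|x|\geq|y|$ and $|z|\geq|y|^3$. Put
$\lambda=-(1-x)^p/(1-y)^q$. With principal logarithms, $\lambda=e^\Lambda$ for
\[
  \Lambda=p\log(1-1/x)-q\log(1-1/y)-\log(1-1/z).
\]
Since $|\log(1-u)+u|\leq|u|^2$ for $|u|\leq1/2$, we have
\[
  \Bigl|\Lambda-\frac qy+\frac px\Bigr|\leq\frac{p+q+1}{|y|^2}\leq\frac{1}{5|y|}.
\]
As $|q/y-p/x|\geq(q-p)/|y|$, this gives $0<|\Lambda|\leq2q/|y|\leq1/5$.
Therefore
\begin{equation}\label{eq:lambda}
  \lambda\neq1,\qquad|\lambda-1|\ll q/|y|,\qquad|\N(\lambda)-1|\ll q/|y|.
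\end{equation}
We claim that there is a constant $c_2$ with
\begin{equation}\label{eq:goal4}
  h(y)\leq c_2(\log q)^3\Bigl(\frac{h(y)}{p}+\log q\Bigr).
\end{equation}

Suppose first that $\N(\lambda)\neq1$. By \eqref{eq:factor},
\[
  \N(\lambda)=\delta^p\,(\delta')^{-q}\,(\alpha/\beta)^{pq}
  \prod_i\eta_i^{pr_i-qr_i'},
\]
with all exponents at most $q^2$ in absolute value. The claim follows from
Theorem~\ref{thm:baker}, together with \eqref{eq:ylarge}, \eqref{eq:ab} and
\eqref{eq:lambda}.

Suppose next that $\N(\lambda)=1$. The integers $1-x$ and $1-y$ are coprime,
because the first divides $y^q$. By Lemma~\ref{lem:deg2},
\[
  \lambda=-\zeta\,(w/\bar w)^{pq},\qquad
  h(w/\bar w)\leq2\bigl(h(y)+\log2\bigr)/p,
\]
with $\zeta$ a root of unity. We apply Theorem~\ref{thm:baker} in $F$ to this
expression for $\lambda$. With \eqref{eq:ylarge} and \eqref{eq:lambda} it gives
$h(y)\ll(h(y)/p+1)\log q$, and the claim holds again.

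By \eqref{eq:goal4}, either $p\leq2c_2(\log q)^3$ or $h(y)\leq2c_2(\log q)^4$.
In the second case \eqref{eq:twolog} gives $p\ll(\log q)^5$. This completes
Step 4.

Steps 3 and 4 together give $q\ll(\log q)^8$. So $q$ is bounded, and hence so is
$p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exponents}]
Let $p$ be an odd prime factor of $m$ if there is one, and let $p=\min(m,4)$
otherwise. Thus $p\mid m$, and $p=2$ only if $m=2$. Define $q\mid n$ in the same
way. Then $\min(p,q)$ is effectively bounded. This is clear if $p$ or $q$ is
even. Otherwise it follows from Proposition~\ref{prop:primes}, applied to
\[
  (x^{m/p})^p+(-y^{n/q})^q=1
\]
with the two terms in the appropriate order.

Suppose that $p\leq q$. Proposition~\ref{prop:super}(1), applied to $f=T^p-1$
and the equation $f(x^{m/p})=y^n$, bounds $n$. Applied next to $f=T^n+1$ and the
equation $f(y)=x^m$, it bounds $m$. In each application $f$ belongs to an
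effectively computable finite list. It has degree $2$ only if $m$ or $n$ equals
$2$, and then $x^m$ and $y^n$ lie outside $K$, as the proposition requires. If
$q<p$, we use $T^q+1$ and then $T^m-1$ in the same way.
\end{proof}

\section{Proof of Theorem \ref{thm:finite}}\label{sec:thm2}

\subsection{Elliptic curves}
For small exponents we replace the norm by the trace on an elliptic curve.

\begin{lemma}\label{lem:elliptic}
Let $E\colon Y^2=X^3+aX+b$ be an elliptic curve over $K$. As $F$ runs over all
CM extensions, there are only finitely many points $P\in E(F)$ with
$X(P)\in\OO_F$ and $X(P)\notin K$.
\end{lemma}

\begin{proof}
Put $H=h(X(P))$ and $Q=P+\bar P\in E(K)$. Since $X(P)\neq X(\bar P)$, we have
$Q\neq O$. The canonical height satisfies $\hat h(Q)\leq4\hat h(P)$, so
$h(X(Q))\leq4H+O(1)$.

Suppose that $H$ is large, and choose an embedding $F\subset\C$ under which
$R=|X(P)|\geq e^H$. Then $|X(\bar P)|=R$ as well. In a complex uniformization of
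$E$, the function $X$ has a double pole at the origin and no other pole. So $P$
and $\bar P$, and therefore $Q$, have elliptic logarithms of size
$O(R^{-1/2})$. It follows that $|X(Q)|\gg R$. Only finitely many complex curves
occur here, one for each embedding of $K$, so the constants depend only on $E$.
Theorem~\ref{thm:siegel} with $\epsilon=1/8$ now gives $H\leq H/2+O(1)$. Thus $H$
is bounded, and we conclude by Northcott's theorem.
\end{proof}

\subsection{The remaining exponents}

\begin{proof}[Proof of Theorem~\ref{thm:finite}]
There are finitely many roots of unity of degree at most $2[K:\Q]$. So the
solutions in which $x$ or $y$ is a root of unity give finitely many values of
$x^m$. For the other solutions, Theorem~\ref{thm:exponents} allows us to fix
$(m,n)$.

If $n\geq5$, apply Proposition~\ref{prop:super}(2) to $x^m-1=y^n$. If $m\geq5$,
apply it to $y^n+1=x^m$. Every pair with $m,n\leq4$, other than $(2,2)$ and
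$(3,3)$, appears in Table~\ref{tab:curves}. In each row $x^m$ is a polynomial in
$X(P)$ with integer coefficients. Hence $X(P)\notin K$, and
Lemma~\ref{lem:elliptic} leaves finitely many values of $x^m$.

\begin{table}[ht]
\centering
\begin{tabular}{cccc}
\toprule
$m$ & $n$ & $E$ & $P$\\
\midrule
even & $3$ & $Y^2=X^3+1$ & $(y,\ x^{m/2})$\\
$3$ & even & $Y^2=X^3-1$ & $(x,\ y^{n/2})$\\
even & $4$ & $Y^2=X^3+X$ & $(y^2,\ y\,x^{m/2})$\\
$4$ & even & $Y^2=X^3-X$ & $(x^2,\ x\,y^{n/2})$\\
\bottomrule
\end{tabular}
\medskip
\caption{The integral point attached to a solution with small exponents.}
\label{tab:curves}
\end{table}

Finally, let $K=\Q$ and $m=n\in\{2,3\}$. Then $u=x-y$ is a unit of an imaginary
quadratic field, so $u^{12}=1$. For each such $u$, the number $x$ is a root of
$T^m-(T-u)^m-1$, a polynomial of degree $m-1\geq1$. This gives finitely many
further values.
\end{proof}

\begin{remark}
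For general $K$ the pair $(3,3)$ has to be excluded. Let $K=\Q(\sqrt2)$ and
$t=-(17+12\sqrt2)^k$, with $k$ odd. Then $t$ is a totally negative unit congruent
to $1$ modulo $3$, so $u=(t^3-1)/(3t)$ is integral and
$t^2-4u=(4-t^3)/(3t)$ is totally negative. A root $x$ of $T^2-tT+u$ therefore
generates a CM extension, and
\[
  x^3-(-\bar x)^3=t^3-3tu=1.
\]
Here $x^3\notin K$, since otherwise $x^3=1/2$. Letting $k$ vary gives infinitely
many values of $x^3$.
\end{remark}

\end{document}
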